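\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IT}{\mathbb{T}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}

\title{Random Function Values Are Exactly as Powerful\\
as Gaussian Information for Mixed Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We want to recover a periodic function of $d$ variables with mixed smoothness $r>1/2$ from its values at $n$ independent, uniformly distributed points. For $d\ge3$ we show that the worst case error in $L^2$ is strongly equivalent to $c_r\sigma_n$, where $\sigma_n$ is the $n^{\rm th}$ approximation number and
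\[
 c_r=\sqrt{2r-1}\,\left(\frac{\pi}{(2r-1)\sin\frac{\pi}{2r}}\right)^{r}.
\]
The radius of $n$ Gaussian measurements has the same asymptotics, including the constant. For $r=1$, random points thus miss optimal linear information by the factor $\pi$ in every dimension $d\ge3$. We also find the exact constant for the uniform norm. The main tool is a sampling inequality for general reproducing kernel Hilbert spaces. It also implies that least squares approximation on a hyperbolic cross with $N$ frequencies is stable with $(1+\varepsilon)N$ random points if $d\ge3$.
\end{abstract}

\section{The Problem}

Let $r>1/2$ and let $\omega:\IZ\to(0,\infty)$ be such that $\omega(k)/|k|^r$ has a positive finite limit as $|k|\to\infty$. The space $H=H^r_{\rm mix}(\IT^d)$ consists of the functions on the $d$-torus with
\[
 \norm{f}_H^2=\sum_{\mathbf k\in\IZ^d}|\hat f(\mathbf k)|^2\prod_{j=1}^d\omega(k_j)^2<\infty .
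\]
This covers the usual norms. Let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of the embedding of $H$ into $L^2$. By \cite{KSU15} and \cite[Section~2.2]{Kri19}, there is a constant $c=c(\omega,d)>0$ with
\begin{equation}\label{eq:sigma}
 \sigma_n\sim c\,n^{-r}(\ln n)^{r(d-1)},
\end{equation}
where $\sim$ means that the quotient tends to one.

Given $n$ continuous linear functionals on $H$, collected in a mapping $N_n$, the smallest worst case error in $L^q$ that an algorithm based on $N_n$ can have on the unit ball is the radius of information
\[
 \rad(N_n,L^q)=\sup\{\norm{f}_q \mid \norm{f}_H\le1,\ N_n(f)=0\}.
\]
It is attained by the interpolant of minimal norm. We compare three kinds of information for $q=2$.
\begin{itemize}
\item \emph{Optimal information} consists of the $n$ leading Fourier coefficients. Its radius is $\sigma_{n+1}$.
\item \emph{Gaussian information} consists of $n$ linear combinations of the Fourier coefficients with independent standard Gaussian weights. Its radius $\mathcal R_n(\sigma)$ is the circumradius of a random section of an ellipsoid. It is of order $\sigma_n$, see \cite[Section~4.2]{Kri19} and \cite{HKNPU21}.
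\item \emph{Random function values} are given by $N_n(f)=(f(x_1),\dots,f(x_n))$, where the points are independent and uniformly distributed. From now on, $N_n$ denotes this mapping.
\end{itemize}

Krieg \cite{Kri19} asks how much is lost if optimal information is replaced by random information. He observes that Gaussian information and function values both become useful precisely if $\sigma\in\ell^2$, and he leaves this analogy unexplained. At that time, the order of convergence for $H^r_{\rm mix}$ was unknown even for the best points.

Since then, Krieg and M.~Ullrich \cite{KU21,Ull20} proved that random points achieve the order $\sigma_{\lfloor n/\ln n\rfloor}$. The logarithm was reduced in \cite{NSU22} and removed in \cite{DKU23} by passing to a carefully chosen subset of the points. Constructive methods of selection are given in \cite{BSU23,CD24}, and explicit points of optimal order in \cite{KNU26}. None of these improvements applies to the independent points themselves. For $d=1$, and for isotropic smoothness in any dimension, independent points do lose the logarithm because they leave large holes \cite{KS24}. We know of no published result that decides the matter for mixed smoothness. We refer to the surveys \cite{SU23,KU26}.

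\section{Results}

We determine the radius of random function values up to a factor $1+o(1)$. Put
\[
 B=\frac{\pi/(2r)}{\sin(\pi/(2r))}
 \qquad\text{and}\qquad
 c_r=\sqrt{2r-1}\,\left(\frac{2rB}{2r-1}\right)^{r}.
\]

\begin{thm}\label{thm:main}
Let $d\ge3$ and $r>1/2$. Then
\[
 \frac{\rad(N_n,L^2)}{\sigma_n}\to c_r,
 \qquad
 \frac{\mathcal R_n(\sigma)}{\sigma_n}\to c_r,
 \qquad
 \frac{\rad(N_n,L^\infty)}{\sqrt n\,\sigma_n}\to B^r
\]
in probability and in mean as $n\to\infty$.
\end{thm}

The limits depend neither on $d$ nor on the choice of the norm. We have $c_1=\pi$ and $c_2\approx3.80$. In the uniform norm, optimal linear information has the radius $(\sum_{k>n}\sigma_k^2)^{1/2}$, see \cite{CKS16}. Random points miss this value by the factor $\sqrt{2r-1}\,B^r$, which is $\pi/2$ for $r=1$.

The first two limits are instances of a single statement. Let $(D,\mathcal A,\mu)$ be a probability space, let $(b_k)$ be an orthonormal system in $L^2(\mu)$, and let $x_1,x_2,\dots$ be independent with distribution $\mu$. For a nonincreasing positive sequence $\sigma\in\ell^2$, we consider the space $H$ of all
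\[
 f=\sum_k f_kb_k \qquad\text{with}\qquad \norm{f}_H^2=\sum_k\sigma_k^{-2}|f_k|^2<\infty .
\]
We treat two cases.
\begin{itemize}
\item[(U)] $|b_k(x)|=1$ for all $k$ and $x$.
\item[(G)] $D$ is the set of real sequences $x$ with $\sum\sigma_k^2x(k)^2<\infty$, the measure $\mu$ is the standard Gaussian product measure, and $b_k(x)=x(k)$.
\end{itemize}
In case (G), a function value is a Gaussian measurement, so that $\rad(N_n,L^2)=\mathcal R_n(\sigma)$. Let $\Lambda_n\ge1$ be numbers such that
\begin{equation}\label{eq:Lambda_n}
 \norm{f}_4^4\le\Lambda_n\,\norm{f}_2^2\,\big(\norm{f}_2^2+\sigma_n^2\norm{f}_H^2\big)
 \qquad\text{for all } f\in H.
\end{equation}

\begin{thm}\label{thm:universal}
Assume (U) or (G), and let $\sigma_n\sim c\,n^{-r}(\ln n)^{\alpha}$ with $c>0$, $r>1/2$ and $\alpha\in\mathbb R$.
\begin{itemize}
\item[(i)] If $\Lambda_n=o(n/\ln^{3/2}n)$ and $\gamma>c_r$, then $\IP[\rad(N_n,L^2)>\gamma\sigma_n]$ decays faster than any power of $n$.
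\item[(ii)] If $\Lambda_n=o(n)$ and $\gamma<c_r$, then $\IP[\rad(N_n,L^2)\le\gamma\sigma_n]$ tends to zero.
\end{itemize}
\end{thm}

In case (U), inequality \eqref{eq:Lambda_n} always holds with $\Lambda_n$ of order $n$. Hence a saving of slightly more than $\ln^{3/2}n$ over the trivial bound already forces function values to behave like Gaussian information. For mixed smoothness, the saving is $\ln^{d-1}n$.

The upper bounds come from the following nonasymptotic inequality, which holds for any finite or infinite orthonormal system $(b_k)$. Let $q_k>0$ with $\sum1/q_k<\infty$, and put
\[
 Q(f)=\sum_kq_k|f_k|^2,\qquad K(x)=\sum_k\frac{|b_k(x)|^2}{q_k}.
\]
We assume that $K$ is finite everywhere. It is the diagonal of the reproducing kernel of the Hilbert space $V=\{f\mid Q(f)<\infty\}$.

\begin{thm}\label{thm:sampling}
Let $\Lambda\ge1$ be such that
\begin{equation}\label{eq:Lambda}
 \norm{f}_4^4\le\Lambda\,\norm{f}_2^2\,\big(\norm{f}_2^2+Q(f)\big)\qquad\text{for all } f\in V.
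\end{equation}
Let $0<\eta\le1/16$, $t\ge2$ and $n\ge16\,\eta^{-4}\Lambda\,t^{3/2}$. Let $0<\kappa<(1-10\eta)n$ and fix $x_0\in D$ with $K(x_0)\le\kappa$. Then, with probability at least $1-4n\,(e^{-t}+\mu(K>\kappa))$, every $f\in V$ satisfies
\begin{equation}\label{eq:sampling}
 \norm{f}_2^2+\frac{|f(x_0)|^2}{n}\le Q(f)+\frac{1}{(1-10\eta)n-\kappa}\sum_{i=1}^n|f(x_i)|^2 .
\end{equation}
\end{thm}

The sample size has to exceed the bound $\kappa$ on the kernel only by a factor close to one. The logarithm enters through $t$, and it multiplies $\Lambda$ and not $\kappa$. In finite dimension we obtain the following.

\begin{cor}\label{cor:BY}
Let $V$ be spanned by orthonormal functions $b_1,\dots,b_N$ with $\sum|b_k|^2\le N$, and let $\norm{f}_4^4\le\Lambda\norm{f}_2^4$ on $V$. Let $\eta,t,n$ be as in Theorem~\ref{thm:sampling}, with $n'=(1-10\eta)n>N$. Then, with probability at least $1-4ne^{-t}$,
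\[
 \sum_{i=1}^n|f(x_i)|^2\ge\big(\sqrt{n'}-\sqrt N\big)^2\,\norm{f}_2^2\qquad\text{for all } f\in V.
\]
In particular, let $d\ge3$, let $N$ be the size of the hyperbolic cross $\{\mathbf k\in\IZ^d\mid\prod_j\max\{1,|k_j|\}\le T\}$, and let $n\sim\varrho N$ with $\varrho>1$ as $T\to\infty$. Then the smallest singular value of the $n\times N$ matrix $(e^{2\pi i\langle\mathbf k,x_j\rangle})$ is at least $(1-o(1))(\sqrt n-\sqrt N)$ with probability tending to one.
\end{cor}

\begin{rem}[A comparison with known results]
The number $\sqrt n-\sqrt N$ is the asymptotic value for matrices with independent entries \cite{BY93}. In the setting of Corollary~\ref{cor:BY}, the matrix Chernoff bound \cite{Tro12} requires $n$ of order $N\ln N$, and the fourth moment bound of \cite{Oli16} requires $n$ of order $\Lambda N$. Chafa\"i and Tikhomirov \cite{CT18} obtain the sharp value for independent rows if the length of every projection of large rank of a row is concentrated. This is not available for Fourier vectors, since a projection may single out the polynomials that live on one half of the torus.

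Our proof builds on the lower barrier method of Batson, Spielman and Srivastava \cite{BSS12}, which was first applied to independent vectors by Srivastava and Vershynin \cite{SV13}. These arguments follow the trace of an inverse matrix. We follow its kernel at each single point instead, and we truncate the process both in the spectrum and in space. The lower bounds adapt the method of Marchenko and Pastur \cite{MP67} of adding one vector at a time.
\end{rem}

\begin{rem}[What remains open]
We do not settle the case $d=2$. The lower bounds of Theorem~\ref{thm:main} remain true there, but $\Lambda_n$ is of order $n/\ln n$ and Theorem~\ref{thm:universal}(i) does not apply. Moreover, Theorem~\ref{thm:main} places the asymptotic constant of the \emph{best} points between $1$ and $c_r$, and we do not determine it. We also do not know whether the exponent $3/2$ in Theorem~\ref{thm:sampling} can be replaced by $1$.
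\end{rem}

\section{Proofs}

For Hermitian matrices, $A\le A'$ means that $A'-A$ is positive semidefinite. Let $\mathcal F_i$ be the $\sigma$-algebra generated by $x_1,\dots,x_i$.

\subsection{Proof of Theorem~\ref{thm:sampling}}

It is enough to prove \eqref{eq:sampling} on the span of finitely many $b_k$. Indeed, the corresponding events decrease as the span grows, and both sides of \eqref{eq:sampling} are continuous on $V$. We keep the original function $K$. We identify $f$ with its coefficient vector and $Q$ with the diagonal matrix $(q_k)$. The vector $v(x)=(\overline{b_k(x)})_k$ satisfies
\[
 f(x)=v(x)^*f,\qquad \int_D vv^*\d\mu=I,\qquad v(x)^*Q^{-1}v(x)\le K(x).
\]
We use the parameters
\[
 M=(1-8\eta)n,\quad h=\frac{1-\eta}{M},\quad L=\frac{2\sqrt t}{\eta^2},\quad R=\frac{2}{\eta^2},\quad w=\frac1{(1-10\eta)n-\kappa}.
\]
The assumptions give
\begin{equation}\label{eq:parameters}
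 M\ge n/2,\qquad nh\le2,\qquad hL\le\eta^2,\qquad (1-2\eta)M-\kappa\ge1/w>0 .
\end{equation}

We define $\mathcal F_i$-measurable matrices $C_i$, starting with $C_0=(Q+\eta I)^{-1}\le LI$. Given $C_i$, put
\[
 m_i(x)=v(x)^*C_iv(x),\qquad s_i(x)=\norm{C_iv(x)}_2^2,\qquad
 \Gamma_i=\int_{\{s_i\le RM\}}vv^*\d\mu .
\]
Note that $0\le\Gamma_i\le I$. If $m_i(x_{i+1})>\kappa+\eta M$, we say that the process \emph{aborts} and set all later matrices to zero. Otherwise, with $v=v(x_{i+1})$, let
\begin{equation}\label{eq:update}
 \widehat C_{i+1}=C_i+h\,C_i\Gamma_iC_i-\frac1M\,C_ivv^*C_i .
\end{equation}
The matrix $C_{i+1}$ is obtained from $\widehat C_{i+1}$ by lowering all eigenvalues larger than $L$ to $L$. We write $T_{i+1}=\widehat C_{i+1}-C_{i+1}\ge0$.

The first lemma describes the effect of one step on the inverse.

\begin{lemma}\label{lem:step}
As long as the process does not abort, $C_{i+1}$ is positive definite and
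\[
 C_i^{-1}-hI\ \le\ C_{i+1}^{-1}\ \le\ C_i^{-1}-(1-\eta)h\,\Gamma_i+w\,vv^*+L^{-2}\,T_{i+1}.
\]
\end{lemma}

\begin{proof}
By induction, $C=C_i$ is positive definite with $C\le LI$. Put $S=C^{1/2}\Gamma_iC^{1/2}$ and $y=M^{-1/2}C^{1/2}v$. Then $0\le S\le LI$, and \eqref{eq:parameters} gives $M(1-\eta-\norm{y}_2^2)\ge1/w$. Hence
\[
 C^{-1/2}\widehat C_{i+1}C^{-1/2}
 =\eta\Big(I+\frac h\eta S\Big)+(1-\eta)\Big(I-\frac{yy^*}{1-\eta}\Big)
\]
is a convex combination of positive definite matrices. Since inversion is operator convex, its inverse is at most
\[
 \eta I-\frac{hS}{1+hL/\eta}+(1-\eta)I+\frac{yy^*}{1-\eta-\norm{y}_2^2}
 \ \le\ I-(1-\eta)hS+Mw\,yy^* .
\]
We multiply by $C^{-1/2}$ from both sides. The upper bound then follows from the scalar inequality $1/\min\{\lambda,L\}\le1/\lambda+(\lambda-L)_+/L^2$. The lower bound follows from $C_{i+1}\le C+hC^2$ and $(C+hC^2)^{-1}\ge C^{-1}-hI$.
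\end{proof}

Next, we control $m_i$ at a fixed point $x\in D$. Let $\phi_i=C_iv(x)$. As a function, it satisfies $\norm{\phi_i}_2^2=s_i(x)$. We put
\[
 Z_i(x)=\frac1M\sum_{j<i}\Big(\big(1-\tfrac\eta2\big)s_j(x)-|\phi_j(x_{j+1})|^2\Big).
\]
By \eqref{eq:update}, every step without abortion satisfies $m_{j+1}(x)\le m_j(x)+hs_j(x)-|\phi_j(x_{j+1})|^2/M$. Therefore
\begin{equation}\label{eq:budget}
 m_i(x)+\frac{\eta}{2M}\sum_{j<i}s_j(x)\le K(x)+Z_i(x)\qquad\text{whenever } C_i\ne0 .
\end{equation}

\begin{lemma}\label{lem:scalar}
If $K(x)\le\kappa$, then $\IP[\max_{i\le n}Z_i(x)>\eta M]\le e^{-t}$.
\end{lemma}

\begin{proof}
Let $i<n$ and suppose that $C_i\neq0$ and $Z_i(x)\le\eta M$. Then $m_i(x)\le M$ by \eqref{eq:budget}. Lemma~\ref{lem:step} gives $C_i^{-1}\ge Q-2I$, so that $Q(\phi_i)\le m_i(x)+2s_i(x)$. As $s_i(x)\le Lm_i(x)$, assumption \eqref{eq:Lambda} yields
\[
 \norm{\phi_i}_4^4\le\Lambda\,s_i(x)\,(1+3L)\,m_i(x)\le4\Lambda LM\,s_i(x).
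\]
Let $\theta=\eta/(4\Lambda L)$. Using $e^{-y}\le1-y+y^2/2$ for $y\ge0$, we get
\[
 \IE\Big[e^{-\theta|\phi_i(x_{i+1})|^2/M}\,\Big|\,\mathcal F_i\Big]
 \le1-\frac{\theta s_i(x)}M+\frac{\theta^2\norm{\phi_i}_4^4}{2M^2}
 \le\exp\Big(-\frac{\theta(1-\eta/2)s_i(x)}{M}\Big).
\]
If $C_i=0$, then $Z_{i+1}(x)=Z_i(x)$. Thus $e^{\theta Z_i(x)}$, stopped when $Z_i(x)$ first exceeds $\eta M$, is a supermartingale. The probability in question is at most $e^{-\theta\eta M}$, and $\theta\eta M\ge\eta^4n/(16\Lambda\sqrt t)\ge t$.
\end{proof}

The restriction to $\{s_i\le RM\}$ in the definition of $\Gamma_i$ allows us to bound the total amount that is cut off from the spectrum.

\begin{lemma}\label{lem:matrix}
With probability at least $1-ne^{-t}$, the process aborts or $\sum_{i=1}^nT_i\le\eta L^2I$.
\end{lemma}

\begin{proof}
We use the following consequence of Lieb's concavity theorem \cite[Corollary~3.3]{Tro12}. If $A$ is a fixed and $X$ a bounded random Hermitian matrix, then $\IE\tr e^{A+X}\le\tr\exp(A+\log\IE e^X)$.

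Let $X_i=M^{-1}C_ivv^*C_i$ with $v=v(x_{i+1})$ if $s_i(x_{i+1})\le RM$, and let $X_i=0$ otherwise. Then
\[
 X_i\ge0,\qquad \tr X_i\le R,\qquad (1-\eta)\,\IE[X_i\mid\mathcal F_i]=h\,C_i\Gamma_iC_i .
\]
Put $\beta=\eta/R$. Since $e^{-y}\le1-(1-\eta)y$ on $[0,\eta]$ and $\ln y\le y-1$, we have
\[
 \log\IE[e^{-\beta X_i}\mid\mathcal F_i]\le-\beta h\,C_i\Gamma_iC_i .
\]
We apply the quoted inequality $n$ times and use the monotonicity of $\tr\exp$. This gives $\IE\tr e^{\beta W}\le\tr I$ for $W=\sum_{i<n}(hC_i\Gamma_iC_i-X_i)$. As $-\tr W\le nR$, it follows that
\[
 \IE\tr\big(e^{\beta W}-I-\beta W\big)\le\eta n .
\]
The function $e^y-1-y$ is nonnegative, and it is at least $e^y/2$ for $y\ge2$. By Markov's inequality, $W\le(t/\beta)I=2t\eta^{-3}I$ with probability at least $1-ne^{-t}$. If the process does not abort, we sum \eqref{eq:update} over $i$ and use $C_n\ge0$ to obtain
\[
 \sum_{i=1}^nT_i\le C_0+W\le(\eta^{-1}+2t\eta^{-3})I\le\eta L^2I . \qedhere
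\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Let $\delta=e^{-t}+\mu(K>\kappa)$ and consider the random set
\[
 Y=\big\{x\in D\mid K(x)>\kappa\ \text{ or }\ \max_{i\le n}Z_i(x)>\eta M\big\}.
\]
Lemma~\ref{lem:scalar} and Fubini's theorem give $\IE\mu(Y)\le\delta$. If the process aborts at the point $x_{i+1}$, then by \eqref{eq:budget} this point lies in $\{K>\kappa\}\cup\{Z_i>\eta M\}$. This is a subset of $Y$ which is determined by $\mathcal F_i$. Hence the process aborts with probability at most $n\delta$. Moreover, $\IP[\mu(Y)>1/n]\le n\delta$ and $\IP[x_0\in Y]\le e^{-t}$. Together with Lemma~\ref{lem:matrix}, the following holds with probability at least $1-4n\delta$: the process does not abort, and
\[
 \mu(Y)\le1/n,\qquad x_0\notin Y,\qquad \sum_{i=1}^nT_i\le\eta L^2I .
\]
We fix such a realization.

For $x\notin Y$, the right hand side of \eqref{eq:budget} is at most $M$. Thus $m_n(x)\le M$, and there are at most $2M/(\eta R)=\eta M$ indices $i<n$ with $s_i(x)>RM$. This shows that
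\[
 \sum_{i<n}f^*\Gamma_if\ge(n-\eta M)\int_{D\setminus Y}|f|^2\d\mu .
\]
We sum the upper bounds of Lemma~\ref{lem:step}. With $b=(1-\eta)h(n-\eta M)$, we get
\[
 f^*C_n^{-1}f\le Q(f)+2\eta\norm{f}_2^2-b\int_{D\setminus Y}|f|^2\d\mu+w\sum_{i=1}^n|f(x_i)|^2 .
\]
Here $b\le nh\le2$ and $b\ge(1-2\eta)(1+7\eta)\ge1+4\eta$. By the Cauchy--Schwarz inequality and \eqref{eq:Lambda},
\[
 b\int_Y|f|^2\d\mu\le2\sqrt{\Lambda/n}\,\big(\norm{f}_2^2+Q(f)\big)\le\eta\big(\norm{f}_2^2+Q(f)\big).
\]
Finally, $|f(x_0)|^2\le m_n(x_0)\,f^*C_n^{-1}f\le M\,f^*C_n^{-1}f$. Altogether,
\[
 (1+\eta)\norm{f}_2^2+\frac{|f(x_0)|^2}M\le(1+\eta)Q(f)+w\sum_{i=1}^n|f(x_i)|^2 .
\]
We divide by $1+\eta$ and note that $(1+\eta)M\le n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:universal}}

We write $a(f)=\sigma_n^2\norm{f}_H^2$ and $p=1/(2r)\in(0,1)$. For $u>0$ let
\[
 K_{n,u}(x)=\sum_k\frac{|b_k(x)|^2}{\sigma_n^2/\sigma_k^2+u},
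 \qquad
 M_n(u)=\int_DK_{n,u}\d\mu=\sum_k\frac1{\sigma_n^2/\sigma_k^2+u}.
\]
We have $\sigma_n/\sigma_{\lceil yn\rceil}\to y^r$ for every $y>0$. For any $r'\in(1/2,r)$, the quotient $\sigma_k/\sigma_n$ is bounded by a constant multiple of $(k/n)^{-r'}$ for $k\ge n$. Dominated convergence therefore gives
\begin{equation}\label{eq:Phi}
 \frac{M_n(u)}n\to\Phi(u):=\int_0^\infty\frac{\mathrm dy}{y^{2r}+u}=B\,u^{p-1}.
\end{equation}
In case (U), the function $K_{n,u}$ is constant. In case (G), it is a sum of independent squared Gaussians with coefficients at most $1/u$. Its variance is then $O(n)$, and $\mu(K_{n,u}>M_n(u)+\varepsilon n)$ is exponentially small in $n$ for each $\varepsilon>0$ by Bernstein's inequality.

Both bounds are governed by the concave function
\[
 \zeta(u)=\frac1{\Phi(u)}-u=\frac{u^{1-p}}B-u .
\]
It is positive for $u<u_0=B^{-2r}$ and negative for $u>u_0$. It attains its maximum at $u_*=((1-p)/B)^{2r}$, where
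\begin{equation}\label{eq:max}
 \zeta(u_*)=\frac{p\,u_*}{1-p}=c_r^{-2}.
\end{equation}

\subsubsection*{Upper bounds}

\begin{lemma}\label{lem:upper}
Let $\Lambda_n=o(n/\ln^{3/2}n)$, $u>0$ and $0<g<1/\Phi(u)$. Let $x_0\in D$ be arbitrary in case (U) and $x_0=0$ in case (G). The probability that
\[
 (g-u)\norm{f}_2^2+\frac gn\,|f(x_0)|^2\le\sigma_n^2\norm{f}_H^2
\]
fails for some $f\in H$ with $N_n(f)=0$ decays faster than any power of $n$, uniformly in $x_0$.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:sampling} to $Q(f)=(a(f)+u\norm{f}_2^2)/g$, for which $K=gK_{n,u}$. Condition \eqref{eq:Lambda} holds with $\Lambda=\max\{1,g\}\Lambda_n$. Choose $\eta\le1/16$ with $g\Phi(u)<1-11\eta$, and put $\kappa=(1-11\eta)n$. For large $n$ we have $K(x_0)\le\kappa$, and $\mu(K>\kappa)$ is zero or exponentially small. For any fixed $\ell$, the choice $t=\ell\ln n$ is admissible once $n$ is large. It remains to multiply \eqref{eq:sampling} by $g$.
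\end{proof}

For $u=u_*$ and $g$ close to $1/\Phi(u_*)$, the number $g-u$ is close to $c_r^{-2}$. This proves Part~(i) of Theorem~\ref{thm:universal}.

\subsubsection*{Lower bounds}

Let $H_i$ be the space of all $f\in H$ that vanish at $x_1,\dots,x_i$. It is compactly and injectively embedded into $L^2$. Hence it has an orthogonal basis $(\varphi_j)$ that is orthonormal in $L^2$, and we order it such that the numbers $\lambda_j=a(\varphi_j)$ are nondecreasing. For $z\le0$, the reproducing kernel of $H_i$ with respect to the squared norm $a(f)-z\norm{f}_2^2$ is
\begin{equation}\label{eq:kernel}
 k_{i,z}(x,y)=\sum_j\frac{\varphi_j(x)\overline{\varphi_j(y)}}{\lambda_j-z}.
\end{equation}
For $i=n$, we have $\rad(N_n,L^2)^2=\sigma_n^2/\lambda_1$, and we put
\[
 S_n(z)=\frac1n\sum_j\frac1{\lambda_j-z}.
\]
We first compute this function on the negative axis, where no information about $\lambda_1$ is needed.

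\begin{lemma}\label{lem:lower}
Let $\Lambda_n=o(n)$ and $u>u_0$. Then $S_n(n/M_n(u)-u)\to\Phi(u)$ in probability.
\end{lemma}

\begin{proof}
In this proof, we write $M=M_n(u)$, $K=K_{n,u}$ and $z_i=i/M-u$. For large $n$, the numbers $z_0,\dots,z_n$ lie in the interval $[-u,\zeta(u)/2]$ of the negative axis. The letter $c$ and the $O$-symbols stand for constants that do not depend on $n$, $i$, $x$ or the sample. Put
\[
 m_i(x)=k_{i,z_i}(x,x),\qquad k_i=k_{i,z_{i+1}},\qquad s_i(x)=\int_D|k_i(x,y)|^2\d\mu(y).
\]
Then $m_0=K$. As $H_i\subset H$, and as the norms belonging to the $z_i$ are uniformly equivalent, we have $k_i(x,x)\le cK(x)$. From \eqref{eq:kernel} we read off that
\begin{equation}\label{eq:shift}
 s_i(x)\le c\,k_i(x,x)\qquad\text{and}\qquad
 k_i(x,x)-m_i(x)=\frac{s_i(x)}M+O\Big(\frac{K(x)}{n^2}\Big).
\end{equation}
Imposing a zero at $y=x_{i+1}$ gives $m_{i+1}(x)=k_i(x,x)-|k_i(x,y)|^2/k_i(y,y)$. Hence
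\[
 m_{i+1}(x)-m_i(x)=\xi_i(x)+\rho_i(x)+O\big(K(x)/n^2\big),
\]
where
\[
 \xi_i(x)=\frac{s_i(x)-|k_i(x,y)|^2}M,\qquad
 \rho_i(x)=\frac{|k_i(x,y)|^2}{k_i(y,y)}\Big(\frac{k_i(y,y)}M-1\Big).
\]
Quotients with the denominator $k_i(y,y)$ are read as zero if it vanishes.

For fixed $x$, the $\xi_i(x)$ are martingale differences. The function $f=k_i(\cdot,x)$ satisfies $\norm{f}_2^2+a(f)\le cK(x)$. By \eqref{eq:Lambda_n}, we get $\IE\,\xi_i(x)^2\le c\Lambda_nK(x)^2/M^2$, and thus
\[
 \IE\int_D\Big|\sum_{j<i}\xi_j\Big|\d\mu\le c\sqrt{n\Lambda_n}.
\]
Let $e_i=\IE\int_D|m_i/M-1|\d\mu$. By \eqref{eq:shift},
\[
 \int_D|\rho_i|\d\mu=\frac{s_i(y)}{k_i(y,y)}\Big|\frac{k_i(y,y)}M-1\Big|
 \le c\,\Big|\frac{m_i(y)}M-1\Big|+\frac{cK(y)}{n^2}.
\]
Since $y$ is independent of $\mathcal F_i$, the expectation of the right hand side is at most $c(e_i+1/n)$. We sum the increments, divide by $M$, and arrive at
\[
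 e_i\le e_0+c\sqrt{\Lambda_n/n}+\frac cn\sum_{j<i}e_j\qquad\text{for } i\le n .
\]
We have $e_0=0$ in case (U) and $e_0=O(n^{-1/2})$ in case (G). The discrete Gronwall inequality yields $e_n\to0$. The statement follows from $nS_n(z_n)=\int_Dm_n\d\mu$ and \eqref{eq:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}(ii)]
Suppose that the statement is false. Then there is some $\lambda>c_r^{-2}$ such that the probability of $\lambda_1\ge\lambda$ stays away from zero along a subsequence. Along a further subsequence, the convergence in Lemma~\ref{lem:lower} holds almost surely for all rational $u>u_0$. With positive probability, the event $\lambda_1\ge\lambda$ occurs infinitely often along this subsequence. We can therefore fix a realization and infinitely many $n$ for which both properties hold.

For these $n$, the functions $S_n$ are holomorphic on the half-plane $\{\operatorname{Re}z<\lambda\}$. They are locally uniformly bounded, because
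\[
 |S_n(z)|\le\max\Big\{1,\frac{\lambda-z'}{\lambda-\operatorname{Re}z}\Big\}\,S_n(z')\qquad\text{for all } z'<0 .
\]
By Montel's theorem, a subsequence converges locally uniformly to a holomorphic function $S$. Since $n/M_n(u)-u\to\zeta(u)$, we have $S(\zeta(u))=\Phi(u)$ for all rational $u>u_0$, and by continuity for all $u>u_0$.

The function $\zeta$ maps $(u_0,\infty)$ onto $(-\infty,0)$. As $S$ is nondecreasing on $(-\infty,\lambda)$, it is positive on this whole interval. Moreover, $\Phi$ is a bijection of $(0,\infty)$ with a real analytic inverse. Thus both sides of
\[
 z=\zeta\big(\Phi^{-1}(S(z))\big)
\]
are real analytic on $(-\infty,\lambda)$. They agree for $z<0$, and hence for all $z<\lambda$. But the right hand side never exceeds $c_r^{-2}$ by \eqref{eq:max}. This contradicts $\lambda>c_r^{-2}$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:BY}}

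It remains to verify the fourth moment condition. Let $\nu(\mathbf k)=\prod_j\max\{1,|k_j|\}$.

\begin{lemma}\label{lem:L4}
There is a constant $A_d$ such that every continuous $f:\IT^d\to\mathbb C$ satisfies
\[
 \norm{f}_4^4\le A_d\,\norm{f}_2^2\sum_{\mathbf k\in\IZ^d}\nu(\mathbf k)\,|\hat f(\mathbf k)|^2 .
\]
\end{lemma}

\begin{proof}
The classical embedding $H^{1/4}(\IT)\hookrightarrow L^4(\IT)$ states that $\norm{f}_4^2\le A\sum_k\nu(k)^{1/2}|\hat f(k)|^2$ for $d=1$. For $d>1$, let $F_k$ be the $k^{\rm th}$ Fourier coefficient of $f$ in the first variable, which is a function of the other variables. We apply the embedding in the first variable and the triangle inequality in $L^2$ in the others, and get $\norm{f}_4^2\le A\sum_k\nu(k)^{1/2}\norm{F_k}_4^2$. By induction,
\[
 \norm{f}_4^2\le A^d\sum_{\mathbf k\in\IZ^d}\nu(\mathbf k)^{1/2}|\hat f(\mathbf k)|^2 .
\]
The Cauchy--Schwarz inequality completes the proof.
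\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T=\sigma_n^{-1/r}$, which is of order $n/\ln^{d-1}n$ by \eqref{eq:sigma}. Since $2r>1$, we have
\[
 \nu(\mathbf k)\le T\big(1+\sigma_n^2\,\nu(\mathbf k)^{2r}\big).
\]
By Lemma~\ref{lem:L4}, the space $H^r_{\rm mix}(\IT^d)$ satisfies \eqref{eq:Lambda_n} with $\Lambda_n=O(n/\ln^{d-1}n)$. This is $o(n)$ for $d\ge2$ and $o(n/\ln^{3/2}n)$ for $d\ge3$. In case (G) we may take $\Lambda_n=3$. Theorem~\ref{thm:universal} now gives the first two limits in probability.

We turn to the uniform norm. Let $u<u_0$. Then $g=u$ is admissible in Lemma~\ref{lem:upper}. Hence, for each fixed $x_0$, the bound
\[
 |f(x_0)|\le u^{-1/2}\sqrt n\,\sigma_n\qquad\text{for all $f$ with $\norm{f}_H\le1$ and $N_n(f)=0$}
\]
fails with a probability that decays faster than any power of $n$. The unit ball of $H$ is uniformly H\"older continuous with any exponent $0<\tau<\min\{1,r-1/2\}$, because $\sum_{\mathbf k}\nu(\mathbf k)^{2\tau-2r}<\infty$. So there is a grid with polynomially many points on which the maximum of any such $|f|$ is at least $\norm{f}_\infty-\sigma_n$. A union bound over the grid gives
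\[
 \rad(N_n,L^\infty)\le u^{-1/2}\sqrt n\,\sigma_n+\sigma_n
\]
with a failure probability of the same kind. On the other hand, \eqref{eq:kernel} shows for every $z<0$ that
\[
 \rad(N_n,L^\infty)^2=\sigma_n^2\,\sup_xk_{n,0}(x,x)\ge\sigma_n^2\sum_j\frac1{\lambda_j}\ge n\sigma_n^2\,S_n(z).
\]
By Lemma~\ref{lem:lower}, this is at least $(\Phi(u)-o(1))\,n\sigma_n^2$ with probability tending to one, for every $u>u_0$. We let $u$ tend to $u_0$ in both estimates. Since $\Phi(u_0)=1/u_0=B^{2r}$, the third limit holds in probability.

All three radii are bounded by a constant, the normalizing factors decay polynomially, and the upper bounds fail with a probability that decays faster than any power of $n$. Therefore the limits also hold in mean.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BY}]
We apply Theorem~\ref{thm:sampling} with $Q(f)=\sqrt{N/n'}\,\norm{f}_2^2$ and $\kappa=\sqrt{Nn'}$. Then $K\le\kappa<n'$, and \eqref{eq:sampling} gives
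\[
 \sum_{i=1}^n|f(x_i)|^2\ge\big(1-\sqrt{N/n'}\big)\big(n'-\sqrt{Nn'}\big)\norm{f}_2^2=\big(\sqrt{n'}-\sqrt N\big)^2\norm{f}_2^2 .
\]
For the hyperbolic cross, Lemma~\ref{lem:L4} allows us to take $\Lambda=A_dT$, while $N$ is of order $T\ln^{d-1}T$. If $d\ge3$, then $t=2\ln n$ and any fixed small $\eta$ are admissible for large $T$.
\end{proof}

\end{document}
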